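\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Pp}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cI}{\mathcal I}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Leb}{Leb}

\begin{document}
\title{Large deviations for the empirical measure of Gaussian matrices with hierarchical variance profiles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the empirical eigenvalue measure of complex Gaussian Hermitian matrices with a variance profile $\sigma$. A large deviation upper bound at speed $N^2$ has been known for this model since 2002. We prove a full large deviation principle for every hierarchical profile, that is, every profile obtained by repeatedly gluing two blocks with a constant variance between them, and for continuous limits of such profiles. No ordering or smallness of the variances is required, and all $2\times2$ block profiles are covered. The rate function is given by a variational problem over concave surfaces. We also obtain the left tail of the largest eigenvalue, and we show that the joint law of the eigenvalues is log-concave when the variances decrease toward the diagonal.
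\end{abstract}

\section{Introduction}

The typical spectrum of a large Hermitian matrix with independent entries is well understood. If all entries have variance $1/N$, the empirical measure of the eigenvalues converges to the semicircle law \cite{Wi}. If the $(i,j)$ entry has variance $\sigma(i/N,j/N)^2/N$, it converges to a measure $\mu_\sigma$ determined by the Dyson equation \cite{Gi}, and the largest eigenvalue converges to the right edge $r_\sigma$ of its support (see \cite{Hu}).

Deviations from these limits are harder to quantify. For the invariant Gaussian ensembles, the explicit eigenvalue density gives large deviation principles for the empirical measure at speed $N^2$ \cite{BAG} and for the largest eigenvalue at speed $N$ \cite{BDG}. Without invariance, most results concern speeds smaller than $N^2$. This is the case for the empirical measure of matrices with heavier than Gaussian tails \cite{BC} or sparse entries \cite{Au}, and for the largest eigenvalue of sub-Gaussian matrices \cite{GH,CDG}. For variance profiles, Husson \cite{Hu} proved a large deviation principle for the largest eigenvalue under an assumption on $\sigma$, which Ducatez, Guionnet and Husson later removed \cite{DGH}. At the speed $N$ of these two works the empirical measure cannot move, and the rate function is infinite to the left of $r_\sigma$.

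The speed $N^2$ is a problem even for Gaussian entries. Guionnet \cite{G02} proved an upper bound for the empirical measure by stochastic calculus. To our knowledge, full principles were available only for models that reduce to invariant ensembles or to spherical integrals. Examples are Wishart matrices \cite{HP} and the sum of a GUE matrix and an independent matrix \cite{GZ}. By iteration, the latter reaches nested block profiles whose variances increase toward the diagonal. It does not reach a general $2\times2$ block profile, nor a GUE matrix with three diagonal blocks erased. The difficulty is that a variance profile defines a model with several matrices. For such models, the upper bound given by stochastic calculus \cite{BCG} is now known not to be sharp in general \cite{OAI,Je}.

In this article we prove the full principle for all hierarchical profiles. We do not tilt the measure. Instead we use the fact that the spectra of a GUE matrix and of two complementary diagonal blocks are the boundary values of a random discrete concave function on a rectangle, a hive. We prove a large deviation principle for this hive, and we deduce one for the operation of gluing two \emph{arbitrary} Hermitian matrices by a Gaussian block. This operation can then be iterated.

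The closest earlier work is that of Narayanan and Sheffield \cite{NS}. They introduced the surface tension of hives and used it to obtain the large deviations of the spectrum of $A+UBU^*$ for regular spectra of $A$ and $B$, a problem partly solved in \cite{BGH}. Our volume estimates follow their strategy, which goes back to \cite{CKP}. We prove them in full, because we need free and possibly unbounded boundary data. Hives and their relation to Horn's problem are due to Knutson and Tao \cite{KT1,KT2}, see also \cite{CZ}. The link between Horn's problem and diagonal blocks is classical \cite{LP}.

Section \ref{rate} defines the rate function. Section \ref{scheme} reduces the case of three spectra to two volume estimates, proved in Sections \ref{upper} and \ref{lower}. Section \ref{glue} treats the gluing operation and positive block profiles, and Section \ref{approx} the remaining profiles. Sections \ref{left} and \ref{logc} deal with the largest eigenvalue and with log-concavity.

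\subsection{Variance profiles}

\begin{defi}
A symmetric matrix $(\sigma_{kl})_{k,l\le p}$ with non-negative entries is \emph{hierarchical} if $p=1$, or if $\{1,\dots,p\}$ splits into two non-empty parts such that $\sigma_{kl}$ takes a single value when $k$ and $l$ lie in different parts, and the two principal submatrices are hierarchical.
\end{defi}

We fix the binary tree $\cT$ of successive splittings. Its vertices are subsets of $\{1,\dots,p\}$ and its leaves are the singletons. An inner vertex $v$ has two children $v',v''$, and $\sigma_v$ is the value of $\sigma$ on $v'\times v''$. For a leaf we put $\sigma_{\{k\}}=\sigma_{kk}$.

Every $2\times2$ matrix is hierarchical. So is every matrix whose off-diagonal entries are constant, or depend only on $\max(k,l)$, or are any function of an ultrametric distance. The diagonal is always arbitrary.

\textbf{Piecewise constant profiles.} Let $(\sigma_{kl})$ be hierarchical and let $I_1,\dots,I_p$ be a partition of $[0,1]$ into intervals of lengths $\alpha_k>0$. The profile is the function $\sigma$ equal to $\sigma_{kl}$ on $I_k\times I_l$. We take a partition of $\{1,\dots,N\}$ into sets $I_k^{(N)}$ with $|I_k^{(N)}|/N\to\alpha_k$, and we put $\Sigma_N(i,j)=\sigma_{kl}$ on $I_k^{(N)}\times I_l^{(N)}$. We write $\alpha_v=\sum_{k\in v}\alpha_k$.

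\textbf{Continuous profiles.} A continuous function $\sigma$ on $[0,1]^2$ is hierarchical if it is a uniform limit of profiles of the previous kind. In this case $\Sigma_N$ is any symmetric matrix with $\max_{i,j}|\Sigma_N(i,j)-\sigma(i/N,j/N)|\to0$. An example is $\sigma(x,y)=g(\min_{[x\wedge y,\,x\vee y]}u)$, for any continuous functions $u$ and $g\ge0$.

\subsection{The matrix model}

A \emph{GUE matrix} will mean a Hermitian matrix $W$ of size at most $N$ with density proportional to $\exp(-\frac N2\Tr W^2)$. Our model is the entrywise product
\[X_N=\Sigma_N\odot W_N,\]
where $W_N$ is a GUE matrix of size $N$.

We denote by $\lambda(A)$ the vector of eigenvalues of $A$ in non-increasing order. For a vector $a$ of any length we put $\mu_a=N^{-1}\sum_i\delta_{a_i}$, and $\mu_A=\mu_{\lambda(A)}$. Thus the empirical measure of a block of size $m$ has mass $m/N$. Finite measures carry the weak topology. We metrize it by
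\[d(\mu,\nu)=\sup_\varphi\Big|\int\varphi\,d\mu-\int\varphi\,d\nu\Big|,\]
where the supremum is over functions whose sup norm, Lipschitz constant and total variation are at most $1$. Open balls are denoted $B(\mu,r)$. All large deviation principles below have speed $N^2$.

\subsection{Statement of the results}

\begin{theo}\label{main}
Let $\sigma$ be a hierarchical profile, piecewise constant or continuous. Then $\mu_{X_N}$ satisfies a large deviation principle with speed $N^2$ and a good rate function $I_\sigma$, which depends only on $\sigma$ and vanishes only at $\mu_\sigma$. In other words, for every Borel set $E$ of probability measures,
\[-\inf_{E^\circ}I_\sigma\le\liminf_{N\to\infty}\frac{\log\Pp(\mu_{X_N}\in E)}{N^2}\le\limsup_{N\to\infty}\frac{\log\Pp(\mu_{X_N}\in E)}{N^2}\le-\inf_{\overline E}I_\sigma .\]
The rate function is given by \eqref{formula} if $\sigma$ is piecewise constant and positive, and by \eqref{gamma} in general.
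\end{theo}

This is a consequence of the next result, in which the diagonal blocks need not be Gaussian. They may for instance be deterministic.

\begin{theo}\label{gluing}
Let $m+n\le N$, with $m/N\to\alpha>0$ and $n/N\to\alpha'>0$. Let $A$ and $B$ be Hermitian matrices of sizes $m$ and $n$. Let $G$ be an $m\times n$ matrix of independent standard complex Gaussian variables divided by $\sqrt N$. Assume that $A,B,G$ are independent, and that $\mu_A$ and $\mu_B$ satisfy large deviation principles with good rate functions $I$ and $I'$. For $c>0$ put
\[X=\begin{pmatrix}A&cG\\cG^*&B\end{pmatrix}.\]
Then $(\mu_A,\mu_B,\mu_X)$ satisfies a large deviation principle with good rate function
\[(\nu,\nu',\mu)\mapsto I(\nu)+I'(\nu')+K_c(\mu\,|\,\nu,\nu'),\]
where $K_c$ is given by \eqref{K} and \eqref{Kext}.
\end{theo}

The third result gives the deviations of the largest eigenvalue on the side where the rate functions of \cite{Hu,DGH} are infinite.

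\begin{theo}\label{lefttail}
Let $\sigma$ be hierarchical, piecewise constant and positive. For every $x\in\R$,
\[\lim_{N\to\infty}\frac1{N^2}\log\Pp(\lambda_{\max}(X_N)\le x)=-\inf\{I_\sigma(\mu):\mu(]x,+\infty[)=0\}.\]
The limit is finite, and it is non-zero exactly when $x<r_\sigma$.
\end{theo}

The last result holds in finite dimension. It applies in particular to $\sigma_{kl}=1_{k\ne l}$.

\begin{theo}\label{logconcave}
Let $\sigma$ be hierarchical and piecewise constant, with $\max(\sigma_{v'},\sigma_{v''})\le\sigma_v$ at every inner vertex. Then the law of $\lambda(X_N)$ is log-concave for every $N$. Moreover $I_\sigma$ is displacement convex, that is, convex as a function of the quantile function of $\mu$.
\end{theo}

\begin{rem}
We do not settle the problem for arbitrary profiles. A $3\times3$ profile with three distinct off-diagonal values is already out of reach of this method. We also do not treat real or non-Gaussian entries, for which we have no analogue of Proposition \ref{density}.
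\end{rem}

\section{The rate function}\label{rate}

\subsection{The entropy of hives}

For a function $H$ on a lattice rectangle, define
\begin{align*}
D_1H(i,j)&=H(i+1,j)+H(i,j+1)-H(i,j)-H(i+1,j+1),\\
D_2H(i,j)&=H(i+1,j)+H(i+1,j+1)-H(i,j+1)-H(i+2,j),\\
D_3H(i,j)&=H(i,j+1)+H(i+1,j+1)-H(i+1,j)-H(i,j+2).
\end{align*}
We say that $H$ satisfies the \emph{rhombus inequalities} if these quantities are non-negative wherever they are defined. Adding two adjacent inequalities shows that $H$ is then concave along rows and columns. The continuous analogues are
\[\cD_1=-\partial_1\partial_2,\qquad\cD_2=-\partial_1(\partial_1-\partial_2),\qquad\cD_3=-\partial_2(\partial_2-\partial_1).\]
For $\mathbf p\in[0,\infty[^3$ put $q_{\mathbf p}(x,y)=-\frac12(p_1(x+y)^2+p_2x^2+p_3y^2)$. Then $D_rq_{\mathbf p}=\cD_rq_{\mathbf p}=p_r$.

Let $V_L(\mathbf p,\delta)$ be the Lebesgue measure of the set of $H:\{1,\dots,L\}^2\to\R$ that satisfy the rhombus inequalities and $|H-q_{\mathbf p}|\le\delta L^2$. We define
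\[s(\mathbf p)=\inf_{\delta>0}\limsup_{L\to\infty}\frac1{L^2}\log V_L(\mathbf p,\delta).\]
Up to sign, this is a box version of the surface tension of \cite{NS}, which is defined with periodic boundary conditions. We will not need to compare the two.

The following change of coordinates will be used twice.

\begin{rem}\label{simplex}
Choose $k$ points of a lattice rectangle outside its first row and first column. At each of them, replace the coordinate $H(i,j)$ by $D_1H(i-1,j-1)$. This map is triangular in the lexicographic order with diagonal entries $\pm1$, so it preserves volume. The sum of $D_1H$ over the whole rectangle telescopes to a signed sum of the four corner values. If this sum is at most $t$ and $D_1H\ge0$, the $k$ new coordinates lie in a simplex of volume $t^k/k!\le(et/k)^k$.
\end{rem}

\begin{lemma}\label{sprop}
The function $s$ is upper semicontinuous and non-decreasing in each coordinate. It satisfies $s(t\mathbf p)=s(\mathbf p)+\log t$ for $t>0$, and
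\[\log\big(\tfrac12\min_rp_r\big)\le s(\mathbf p)\le1+\log p_1.\]
It is continuous on $]0,\infty[^3$.
\end{lemma}

\begin{proof}
For $\mathbf p'$ close to $\mathbf p$ we have $V_L(\mathbf p',\delta)\le V_L(\mathbf p,2\delta)$ for all $L$, which gives semicontinuity. Monotonicity follows from the translation $H\mapsto H+q_{\mathbf p'}$, and homogeneity from $H\mapsto tH$. These two properties imply continuity on the open orthant.

Every $H$ with $|H-q_{\mathbf p}|\le\frac14\min_rp_r$ satisfies the rhombus inequalities, which gives the lower bound. For the upper bound, apply Remark \ref{simplex} with $k=(L-1)^2$ and $t=(p_1+4\delta)L^2$. The other $2L-1$ coordinates contribute a factor $e^{o(L^2)}$.
\end{proof}

Fix $\alpha,\alpha'>0$ with $\alpha+\alpha'\le1$, and let $R=[0,\alpha]\times[0,\alpha']$. Let $\cC$ be the space of continuous concave functions on $R$ that vanish at the origin, with the uniform norm. The boundary derivatives of $f\in\cC$ are defined almost everywhere by
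\[a_f(t)=\partial_1f(t,0),\qquad b_f(t)=\partial_2f(\alpha,t),\qquad
\gamma_f(t)=\begin{cases}\partial_2f(0,t)&t<\alpha',\\ \partial_1f(t-\alpha',\alpha')&t>\alpha',\end{cases}\]
on $]0,\alpha[$, $]0,\alpha'[$ and $]0,\alpha+\alpha'[$ respectively. Let $T(f)=(\nu,\nu',\mu)$ be the images of Lebesgue measure by $a_f,b_f,\gamma_f$. The map $T$ is continuous, because uniform convergence of concave functions on an interval implies almost everywhere convergence of their derivatives.

Let $\cH$ be the set of $f\in\cC$ such that $a_f,b_f,\gamma_f$ are square integrable and the four distributions
\[\cD_1f,\quad\cD_2f,\quad\cD_3f,\quad(\partial_2-\partial_1)f\]
are non-negative in the interior of $R$. For $f\in\cH$, let $\cD f(z)\in[0,\infty[^3$ be the density of the absolutely continuous part of $(\cD_1f,\cD_2f,\cD_3f)$. We define
\[S(f)=\int_Rs(\cD f(z))\,dz,\qquad\cS(\nu,\nu',\mu)=\sup\{S(f):f\in\cH,\ T(f)=(\nu,\nu',\mu)\},\]
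with $\sup\emptyset=-\infty$. In $\cS$, the rectangle is determined by the masses of $\nu$ and $\nu'$.

The total mass of $\cD_1f$ is $f(\alpha,0)+f(0,\alpha')-f(\alpha,\alpha')$, which is bounded in terms of $T(f)$. By Lemma \ref{sprop}, $S$ and $\cS$ are therefore well defined in $[-\infty,\infty[$.

\subsection{Definition of the rate functions}

For a finite measure $\mu$ put $m_2(\mu)=\int x^2d\mu$ and $\cE(\mu)=\iint\log|x-y|\,d\mu(x)d\mu(y)$. We call $\mu$ \emph{regular} if $m_2(\mu)<\infty$ and $\cE(\mu)>-\infty$. Let
\[e(\alpha)=\alpha^2\big(\tfrac12\log\alpha-\tfrac34\big).\]
If $W$ is a GUE matrix of size $m\sim\alpha N$ and $c>0$, then by \cite{BAG} and scaling, $\mu_{cW}$ satisfies a large deviation principle with good rate function
\begin{equation}\label{leaf}
I_{\alpha,c}(\nu)=\frac{m_2(\nu)}{2c^2}-\cE(\nu)+\alpha^2\log c+e(\alpha)
\end{equation}
on regular measures of mass $\alpha$, and $+\infty$ elsewhere.

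For regular $\nu,\nu'$ of masses $\alpha,\alpha'$ and regular $\mu$, define
\begin{equation}\label{K}
\begin{split}
K_c(\mu\,|\,\nu,\nu')={}&\frac{m_2(\mu)-m_2(\nu)-m_2(\nu')}{2c^2}+2\alpha\alpha'\log c\\
&-\frac{\cE(\mu)-\cE(\nu)-\cE(\nu')}2-\cS(\nu,\nu',\mu).
\end{split}
\end{equation}
We put $K_c(\mu\,|\,\nu,\nu')=+\infty$ if $\mu$ is not regular. If $\nu$ or $\nu'$ is not regular, we take regular measures $\nu_k\to\nu$ and $\nu_k'\to\nu'$ of the same masses and put
\begin{equation}\label{Kext}
K_c(\mu\,|\,\nu,\nu')=\sup_{\eta>0}\liminf_{k\to\infty}\inf_{B(\mu,\eta)}K_c(\cdot\,|\,\nu_k,\nu_k').
\end{equation}
The proof will show that this does not depend on the chosen sequences.

Now let $\sigma$ be piecewise constant and positive. Denote by $v^\uparrow$ the parent of $v$, with the convention $\sigma_{v^\uparrow}^{-2}=0$ at the root. Then
\begin{equation}\label{formula}
\begin{split}
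I_\sigma(\mu)=C_\sigma+\inf\Big\{&\frac12\sum_{v\in\cT}\big(\sigma_v^{-2}-\sigma_{v^\uparrow}^{-2}\big)m_2(\mu_v)-\frac12\cE(\mu)\\
&-\frac12\sum_{k=1}^p\cE(\mu_{\{k\}})-\sum_{v\text{ inner}}\cS(\mu_{v'},\mu_{v''},\mu_v)\Big\}.
\end{split}
\end{equation}
The infimum is over families $(\mu_v)_{v\in\cT}$ of regular measures of masses $\alpha_v$ that equal $\mu$ at the root, and
\[C_\sigma=\sum_{k,l}\alpha_k\alpha_l\log\sigma_{kl}+\sum_ke(\alpha_k).\]

For any other hierarchical profile, choose positive piecewise constant hierarchical profiles $\sigma^k$ converging uniformly to $\sigma$. This is possible because adding a constant preserves the hierarchy. Then
\begin{equation}\label{gamma}
I_\sigma(\mu)=\sup_{\eta>0}\liminf_{k\to\infty}\inf_{B(\mu,\eta)}I_{\sigma^k}.
\end{equation}

\subsection{The case of $2\times2$ block profiles}

For $p=2$ and $\mu$ regular, formula \eqref{formula} reads
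\begin{multline*}
I_\sigma(\mu)=C_\sigma+\frac{m_2(\mu)}{2\sigma_{12}^2}-\frac{\cE(\mu)}2\\
+\inf_{\nu_1,\nu_2}\Big\{\frac12\sum_{k=1,2}\Big[\big(\sigma_{kk}^{-2}-\sigma_{12}^{-2}\big)m_2(\nu_k)-\cE(\nu_k)\Big]-\cS(\nu_1,\nu_2,\mu)\Big\}.
\end{multline*}
Here $\nu_1,\nu_2$ are the spectral measures of the two diagonal blocks. The formula holds for all positive values of the parameters, including the range in which the assumption of \cite{Hu} fails.

\section{Scheme of the proof}\label{scheme}

\subsection{Exponential tightness and general tools}

The Hoffman--Wielandt and interlacing inequalities give, for Hermitian matrices of the same size at most $N$,
\begin{equation}\label{lip}
d(\mu_X,\mu_Y)\le\min\Big\{\frac{\|X-Y\|_{HS}}{\sqrt N},\ \frac{\operatorname{rank}(X-Y)}N\Big\}.
\end{equation}
For a GUE matrix $W$, the variable $N\Tr W^2$ is a chi-square with at most $N^2$ degrees of freedom. Hence
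\begin{equation}\label{tail}
\Pp(\Tr W^2>MN)\le e^{-N^2(M/4-1)}.
\end{equation}
In particular $\mu_{X_N}$ is exponentially tight.

Besides the contraction principle, we use two standard facts about sequences $Y_N$ in a Polish space.

\begin{itemize}
\item[(A)] $Y_N$ satisfies a large deviation principle with good rate function $I$ if and only if it is exponentially tight and, for every $y$, the lower and upper limits of $N^{-2}\log\Pp(Y_N\in U)$ both tend to $-I(y)$ as the neighbourhood $U$ shrinks to $y$ \cite[Section 4.1 and Lemma 1.2.18]{DZ}.
\item[(B)] Let $Y_N$ be exponentially tight, and let $Y_N^k$ satisfy large deviation principles with good rate functions $I_k$. Assume that for every $\eta>0$,
\[\lim_k\limsup_NN^{-2}\log\Pp(d(Y_N,Y_N^k)>\eta)=-\infty.\]
Then $Y_N$ satisfies a large deviation principle with good rate function $\sup_\eta\liminf_k\inf_{B(y,\eta)}I_k$ \cite[Theorem 4.2.16 and Lemma 1.2.18]{DZ}.
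\end{itemize}

\subsection{From eigenvalues to hives}

Let $m,n$ be as in Theorem \ref{gluing}. Let $\cH_{m,n}$ be the convex cone of functions $H:\{0,\dots,m\}\times\{0,\dots,n\}\to\R$ that satisfy the rhombus inequalities together with
\[H(0,0)=0,\qquad H(0,n)\ge H(1,n-1).\]
For $1\le i\le m$ and $1\le j\le n$ put
\begin{align*}
Na_i&=H(i,0)-H(i-1,0),&Nb_j&=H(m,j)-H(m,j-1),\\
N\gamma_j&=H(0,j)-H(0,j-1),&N\gamma_{n+i}&=H(i,n)-H(i-1,n).
\end{align*}
The vectors $a,b,\gamma$ are non-increasing. This follows from concavity along rows and columns and from
\begin{equation}\label{corner}
N(\gamma_n-\gamma_{n+1})=D_1H(0,n-1)+H(0,n)-H(1,n-1).
\end{equation}
Let $\Delta(a)=\prod_{i<j}(a_i-a_j)$ and $\Pi_m=\prod_{k=0}^{m-1}k!$.

\begin{prop}\label{density}
Let $W$ be a GUE matrix of size $m+n$, with diagonal blocks $A,B$ of sizes $m,n$. Then $(\lambda(A),\lambda(B),\lambda(W))$ has the law of $(a,b,\gamma)$ when $H$ has on $\cH_{m,n}$ the density
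\begin{equation}\label{dens}
\frac1{Z_N}\Delta(a)\Delta(b)\Delta(\gamma)e^{-N|\gamma|^2/2},\qquad Z_N=\frac{(2\pi)^{(m+n)/2}\,\Pi_m\Pi_n}{N^{(m^2+n^2)/2-m-n}}.
\end{equation}
\end{prop}

This is the semiclassical form of the Littlewood--Richardson rule. We prove it in Appendix \ref{app}. Since $\log\Pi_m=\frac{m^2}2\log m-\frac34m^2+o(m^2)$, we have
\[N^{-2}\log Z_N\to e(\alpha)+e(\alpha').\]

Cut each lattice square along the diagonal joining $(i+1,j)$ to $(i,j+1)$, and extend $H$ affinely on each triangle. The rhombus inequalities say that the extension is concave across each interior edge, so that $\cD_rH\ge0$ as distributions. On the square with lower left corner $(i,j)$, the derivative $(\partial_2-\partial_1)H$ equals
\[\ell(i,j)=H(i,j+1)-H(i+1,j).\]
We have $D_2H(i,j)=\ell(i+1,j)-\ell(i,j)$ and $D_3H(i,j)=\ell(i,j)-\ell(i,j+1)$. Therefore $\ell\ge\ell(0,n-1)\ge0$. We define $f_H\in\cC$ by
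\[f_H(x,y)=N^{-2}H(mx/\alpha,\,ny/\alpha').\]

\subsection{Large deviation upper and lower bounds}

For $f\in\cH$ with $T(f)=(\nu,\nu',\mu)$, define
\[J(f)=e(\alpha)+e(\alpha')+\frac{m_2(\mu)}2-\frac{\cE(\nu)+\cE(\nu')+\cE(\mu)}2-S(f),\]
and put $J=+\infty$ on $\cC\setminus\cH$. We call $g\in\cH$ \emph{strict} if it is smooth in a neighbourhood of $R$ and $\cD_1g,\cD_2g,\cD_3g,(\partial_2-\partial_1)g$ are positive on $R$. The next three statements are proved in Sections \ref{upper} and \ref{lower}.

\begin{prop}\label{volup}
For every $f\in\cH$,
\[\lim_{\delta\to0}\limsup_{N\to\infty}\frac1{N^2}\log\Leb\{H\in\cH_{m,n}:\|f_H-f\|\le\delta\}\le S(f).\]
\end{prop}

\begin{prop}\label{vollow}
Let $g$ be strict and $\eta>0$. There are $c_0>0$ and sets $E_N\subset\cH_{m,n}$ such that
\[\liminf_NN^{-2}\log\Leb(E_N)\ge S(g)-\eta,\qquad\sup_{H\in E_N}\|f_H-g\|\to0.\]
Moreover, for $H\in E_N$, the vectors $a,b,\gamma$ have entries bounded by $1/c_0$ and consecutive gaps at least $c_0/N$.
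\end{prop}

\begin{lemma}\label{smooth}
For every $f\in\cH$ there are strict functions $g_k\to f$ with $\limsup_kJ(g_k)\le J(f)$.
\end{lemma}

They imply the case of Theorem \ref{gluing} in which the whole matrix is invariant.

\begin{prop}\label{triple}
Let $W$ be a GUE matrix of size $m+n$ and $c>0$. Let $A,B$ be the diagonal blocks of $cW$. Then $(\mu_A,\mu_B,\mu_{cW})$ satisfies a large deviation principle with a good rate function. For regular $\nu,\nu'$ of masses $\alpha,\alpha'$, its value at $(\nu,\nu',\mu)$ is
\[I_{\alpha,c}(\nu)+I_{\alpha',c}(\nu')+K_c(\mu\,|\,\nu,\nu').\]
\end{prop}

\begin{proof}
By scaling and the homogeneity of $s$, we may take $c=1$. Let $H$ have the density \eqref{dens}. We first show, using (A), that $f_H$ satisfies a large deviation principle in $\cC$ with good rate function $J$.

\emph{Tightness.} Let $\Omega_M=\{|a|^2+|b|^2+|\gamma|^2\le2MN\}$. By Proposition \ref{density} and \eqref{tail}, $\Pp(\Omega_M^c)\le e^{-N^2(M/4-1)}$. Since $D_1H\ge0$, we have
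\[N\gamma_{n+i}\le H(i,j)-H(i-1,j)\le Na_i,\qquad Nb_j\le H(i,j)-H(i,j-1)\le N\gamma_j.\]
By the Cauchy--Schwarz inequality, the functions $f_H$ with $H\in\Omega_M$ are uniformly $\frac12$-H\"older. They lie in a compact subset of $\cC$.

Suppose that $H\in\Omega_M$ and $f_H\to f$ along a sequence of values of $N$. The boundary derivatives converge almost everywhere, so
\begin{equation}\label{bdry}
(\mu_a,\mu_b,\mu_\gamma)\to T(f).
\end{equation}
The four sign conditions pass to the limit, and $a_f,b_f,\gamma_f$ are square integrable by Fatou's lemma. Hence $f\in\cH$.

\emph{Upper bound.} If $f\notin\cH$, the preceding paragraph shows that $\Omega_M\cap\{\|f_H-f\|\le\delta\}$ is empty for $\delta$ small and $N$ large. Let now $f\in\cH$ and $T(f)=(\nu,\nu',\mu)$. For every $K>0$,
\[\frac1{N^2}\log\Delta(a)\le\frac12\iint\max(\log|x-y|,-K)\,d\mu_a(x)d\mu_a(y)+\frac KN,\]
and the same holds for $b$ and $\gamma$. This double integral is weakly continuous on measures with bounded mass and second moment, while $m_2$ is lower semicontinuous. We apply \eqref{bdry} and let $K\to\infty$. On $\Omega_M\cap\{\|f_H-f\|\le\delta\}$, the logarithm of the density \eqref{dens}, divided by $N^2$, is then asymptotically at most
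\[\tfrac12\big(\cE(\nu)+\cE(\nu')+\cE(\mu)-m_2(\mu)\big)-e(\alpha)-e(\alpha')\]
as $N\to\infty$ and then $\delta\to0$. We multiply by the volume given by Proposition \ref{volup} and let $M\to\infty$. This gives the local upper bound $-J(f)$.

\emph{Lower bound.} Let $g$ be strict. On the sets $E_N$ of Proposition \ref{vollow} the entries of $a$ are bounded and $|a_i-a_j|\ge c_0|i-j|/N$, and likewise for $b$ and $\gamma$. By \eqref{bdry} and dominated convergence, the logarithm of the density divided by $N^2$ converges uniformly on $E_N$ to $-J(g)-S(g)$. So every neighbourhood of $g$ has probability at least $e^{-N^2(J(g)+o(1))}$. Lemma \ref{smooth} extends this to every $f\in\cH$.

\emph{Contraction.} By \eqref{bdry}, compactness and the continuity of $T$, the distance between $(\mu_a,\mu_b,\mu_\gamma)$ and $T(f_H)$ tends to $0$ uniformly on each $\Omega_M$. The two sequences are exponentially equivalent. The rate function of the triple is therefore $\inf\{J(f):T(f)=(\nu,\nu',\mu)\}$. By \eqref{leaf} and \eqref{K}, this is the announced expression.
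\end{proof}

\section{Upper bound for the volume}\label{upper}

We prove Proposition \ref{volup}. Fix $K,\eta,\epsilon>0$ with $\epsilon$ small, and let $s^K=\max(s,-K)$. By Lemma \ref{sprop}, $s^K(\cD f)$ is integrable on $R$.

By Alexandrov's theorem \cite[Section 6.4]{EG}, for almost every $z$ the function $w\mapsto f(z+w)-q_{\cD f(z)}(w)$ is affine up to an error $o(|w|^2)$. Almost every $z$ is also a Lebesgue point of $s^K(\cD f)$. Take such a point, put $\mathbf p=\cD f(z)$, and choose $\delta_z>0$ such that
\begin{equation}\label{dz}
\limsup_LL^{-2}\log V_L(\mathbf p,\delta_z)\le s^K(\mathbf p)+\eta.
\end{equation}
For all small $r$, the closed square $Q$ of side $r$ centered at $z$ lies in the interior of $R$ and has two properties:
\begin{itemize}
\item[(i)] on $Q$, the function $f-q_{\mathbf p}$ is within $\delta_zr^2/2$ of an affine function;
\item[(ii)] $r^2s^K(\mathbf p)\le\int_Qs^K(\cD f)+\eta r^2$.
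\end{itemize}
By Vitali's covering theorem, finitely many disjoint such squares $Q_j$ cover $R$ up to an area smaller than $\epsilon$. Let $r_j,\mathbf p^j,\delta_j$ be their parameters. Take $\delta<\min_j\delta_jr_j^2/4$ with $\delta\le1$.

The set $NQ_j$ contains a lattice square $\Lambda_j$ with $L_j=\lfloor r_jN\rfloor$ points on each side. Suppose that $\|f_H-f\|\le\delta$ and that $N$ is large. By (i) and the uniform continuity of $f$, the restriction of $H-q_{\mathbf p^j}$ to $\Lambda_j$ is within $\delta_jL_j^2$ of a fixed affine function. Affine functions do not affect the rhombus inequalities. Hence $H|_{\Lambda_j}$ lies in a fixed set of volume $V_{L_j}(\mathbf p^j,\delta_j)$.

We also have $|H|\le CN^2$, with $C=\|f\|+1$. The values of $H$ on the two axes thus contribute a factor $e^{o(N^2)}$. At most $2\epsilon N^2$ points lie neither on the axes nor in one of the $\Lambda_j$. We apply Remark \ref{simplex} to them with $t=3CN^2$. They contribute at most $\exp(2\epsilon N^2\log(3eC/2\epsilon))$.

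By \eqref{dz} and (ii), the upper limit in Proposition \ref{volup} is at most
\[\int_{\bigcup_jQ_j}s^K(\cD f)+2\eta+2\epsilon\log\frac{3eC}{2\epsilon}.\]
We let $\epsilon\to0$, then $\eta\to0$, and finally $K\to\infty$ by monotone convergence. \qed

\section{Lower bound for the volume}\label{lower}

\subsection{Cutting off a hive in a box}

Let $\psi$ be equal to $0$ on $]-\infty,0]$, to $\sin^2(\pi x/2)$ on $[0,1]$, and to $1$ on $[1,\infty[$. For $0<\kappa<1/4$ define
\[\chi(i,j)=\varphi(i)\varphi(j),\qquad\varphi(t)=\psi\Big(\frac{\min(t,L+1-t)}{\kappa L}\Big).\]
The function $\log\psi$ is non-decreasing and has integral $-2\log2$ on $[0,1]$. Hence
\begin{equation}\label{jac}
\sum_{1\le i,j\le L}\log\chi(i,j)\ge-6\kappa L^2.
\end{equation}
The \emph{depth} of a point $(i,j)$ of the box $\{1,\dots,L\}^2$ is $\min(i,j,L+1-i,L+1-j)$.

\begin{lemma}\label{cut}
Let $0<\delta<1$ and $L\ge\max(\delta^{-1/2},\kappa^{-1})$. Let $H$ belong to the set that defines $V_L(\mathbf p,\delta)$, and put $w=\chi\,(H-q_{\mathbf p})$. There is a constant $C$, depending only on an upper bound for $\mathbf p$, such that:
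\begin{itemize}
\item[(i)] $|w|\le C\sqrt\delta/\kappa^2$ at all points of depth smaller than $10$;
\item[(ii)] $D_rw\ge-p_r-C\sqrt\delta/\kappa^2$ on every rhombus that has a vertex of depth at least $10$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $u=H-q_{\mathbf p}$, so that $|u|\le\delta L^2$. At depth smaller than $10$ we have $\chi\le C/(\kappa L)^2$, which gives (i).

For (ii), let $z_0,\dots,z_3$ be the vertices of the rhombus, with $z_0$ of depth $\rho\ge10$. Then
\[D_rw=\chi(z_0)D_ru+u(z_0)D_r\chi+\sum_{k=1}^3\pm\big(\chi(z_k)-\chi(z_0)\big)\big(u(z_k)-u(z_0)\big).\]
The first term is at least $-p_r$. The gradient of $\chi$ is Lipschitz with constant $C/(\kappa L)^2$, so the second term is at most $C\delta/\kappa^2$ in absolute value. The quadratic vanishing of $\psi$ at $0$ gives
\[|\chi(z_k)-\chi(z_0)|\le C\frac{\min(\rho,\kappa L)}{(\kappa L)^2}.\]

Since $H$ is concave along rows and columns, the second differences of $u$ in these directions are bounded above by a constant. Compare an increment of $u$ near $z_0$ with the average of the $h$ preceding increments, and with the average of the $h$ following ones, for an integer $1\le h\le\rho/2$. This bounds its absolute value by $2\delta L^2/h+Ch$. With $h=\min(\lfloor\rho/2\rfloor,\lceil\sqrt\delta L\rceil)$ we get
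\[|u(z_k)-u(z_0)|\le C\big(\delta L^2/\rho+\sqrt\delta L\big).\]
Each term of the sum is therefore at most $C(\delta/\kappa^2+\sqrt\delta/\kappa)$ in absolute value.
\end{proof}

\subsection{Proof of Proposition \ref{vollow}}

Fix $0<\theta<1/4$ and let $p_*=\min_r\min_R\cD_rg>0$. Cut $R$ into finitely many rectangles $R_j$ such that, coordinatewise,
\[(1-\theta)\mathbf p^j\le\cD g\le(1+\theta)\mathbf p^j\quad\text{on }R_j,\]
where $\mathbf p^j$ is a value of $\cD g$. Take $\kappa=\theta$. Take $\delta$ so small that the error $C\sqrt\delta/\kappa^2$ of Lemma \ref{cut} is at most $\theta p_*/100$. By the definition of $s$, there are integers $L_j$, large enough for Lemma \ref{cut} and independent of $N$, such that
\[V_{L_j}(\mathbf p^j,\delta)\ge\exp\big(L_j^2(s(\mathbf p^j)-\theta)\big).\]

Pack disjoint boxes of side $L_j$ into $\{1,\dots,m\}\times\{1,\dots,n\}$, inside the interior of $NR_j$, so that in total only $o(N^2)$ points remain uncovered. In each box choose any element of the set that defines $V_{L_j}(\mathbf p^j,\delta)$. Form the function $w$ of Lemma \ref{cut}, translated to that box and extended by $0$. At each uncovered point other than the origin choose any value $\xi$ with $|\xi|\le\theta p_*/100$, and put $\xi=0$ elsewhere. Let $E_N$ be the set of all resulting functions
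\[H=N^2g(\cdot/N)+(1-2\theta)\sum_{\text{boxes}}w+\xi.\]

We check that $E_N\subset\cH_{m,n}$ for large $N$. Uniformly, $D_r[N^2g(\cdot/N)]=\cD_rg(\cdot/N)+o(1)$. Consider a rhombus with a vertex of depth at least $10$ in a box of $NR_j$. It lies in that box, and Lemma \ref{cut} (ii) gives
\[D_rH\ge(1-\theta)p_r^j-(1-2\theta)p_r^j-\theta p_*/100-o(1)\ge\theta p_*/2.\]
On any other rhombus, each of the four values is perturbed by at most $\theta p_*/100$, by Lemma \ref{cut} (i). So $D_rH\ge\theta p_*/2$ there too.

The difference $H-N^2g(\cdot/N)$ is bounded independently of $N$. Hence
\[H(0,n)-H(1,n-1)=N\big((\partial_2-\partial_1)g(0,\alpha')+o(1)\big)>0.\]
For the same reason $f_H\to g$ uniformly on $E_N$, and $a,b,\gamma$ are bounded. The lower bound on their gaps follows from $D_rH\ge\theta p_*/2$ and \eqref{corner}.

The map from our choices to $H$ is affine and diagonal. By \eqref{jac},
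\[\liminf_N\frac{\log\Leb(E_N)}{N^2}\ge\sum_j|R_j|\big(s(\mathbf p^j)-7\theta+\log(1-2\theta)\big).\]
On $R_j$ we have $s(\mathbf p^j)\ge s(\cD g)-\log(1+\theta)$. It remains to take $\theta$ small. \qed

\subsection{Proof of Lemma \ref{smooth}}

Let $f\in\cH$. Since $\cD_1f\ge0$ and $f$ is continuous, horizontal increments of $f$ decrease with $y$ and vertical increments decrease with $x$. Hence, for almost every $(x,y)$,
\begin{equation}\label{dom}
\gamma_f(\alpha'+x)\le\partial_1f(x,y)\le a_f(x),\qquad b_f(y)\le\partial_2f(x,y)\le\gamma_f(y).
\end{equation}
Together with $\partial_1f\le\partial_2f$ and concavity, this shows that $\gamma_f$ is non-increasing on its whole interval, as are $a_f$ and $b_f$.

Let $z_0$ be the center of $R$ and $z_\epsilon=z_0+(1-\epsilon)(z-z_0)$. Let $\rho_\epsilon$ be a smooth probability density supported in the ball of radius $\epsilon^2$. For $t>0$ and small $\epsilon$ put
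\[f_\epsilon(z)=(f*\rho_\epsilon)(z_\epsilon)-\text{const},\qquad g=f_\epsilon+tq,\qquad q(x,y)=q_{(1,1,1)}(x,y)+2y,\]
where the constant makes $f_\epsilon(0)=0$. Then $f_\epsilon$ is smooth near $R$ and belongs to $\cH$. The functions $q$ and $g$ are strict. We let $\epsilon\to0$ with $t$ fixed, so that $g\to f+tq$ uniformly, and examine the three terms of $J(g)$.

\emph{Second moment.} The boundary derivatives of $f_\epsilon$ converge almost everywhere to those of $f$. By \eqref{dom} they are dominated by mollified dilates of fixed square integrable functions of one variable, and these converge in $L^2$. So the boundary derivatives converge in $L^2$, and the term $m_2$ converges to its value at $f+tq$.

\emph{Energies.} For $u<u'$ we have $\gamma_g(u)-\gamma_g(u')\ge2t(u'-u)$. The almost everywhere limit of the left side is at least $\gamma_f(u)-\gamma_f(u')$. The same holds for $a$ and $b$. By Fatou's lemma, the lower limit of each of the three energies is at least its value at $f$.

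\emph{Entropy.} Dropping the singular parts of the measures $\cD_rf$ gives
\[\cD g(z)\ge(t,t,t)+(1-\epsilon)^2(\cD f*\rho_\epsilon)(z_\epsilon).\]
The last term converges to $\cD f$ locally in $L^1$, hence almost everywhere along a subsequence. Since $s(t,t,t)$ is finite, Fatou's lemma and Lemma \ref{sprop} give, along that subsequence,
\[\liminf S(g)\ge\int_Rs\big((t,t,t)+\cD f\big)\ge S(f).\]

Finally, the term $m_2$ at $f+tq$ tends to its value at $f$ as $t\to0$. A diagonal extraction concludes the proof. \qed

\section{Gluing two blocks}\label{glue}

For non-increasing vectors $a\in\R^m$ and $b\in\R^n$, let $X(a,b)$ be the matrix of Theorem \ref{gluing} with $A=\diag(a)$ and $B=\diag(b)$. The law of $G$ is invariant under left and right multiplication by unitary matrices. Therefore, given $(A,B)$, the spectrum of $X$ has the law of the spectrum of $X(\lambda(A),\lambda(B))$.

\begin{lemma}\label{cont}
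Let $\nu,\nu'$ have masses $\alpha,\alpha'$ and let $\eta>0$. There is $r>0$ such that the following holds for large $N$. If $\mu_a,\mu_{\tilde a}\in B(\nu,r)$ and $\mu_b,\mu_{\tilde b}\in B(\nu',r)$, then
\[d(\mu_{X(a,b)},\mu_{X(\tilde a,\tilde b)})\le\eta\quad\text{for every value of }G.\]
\end{lemma}

\begin{proof}
Arguing by contradiction, it is enough to consider sequences along which $\mu_a,\mu_{\tilde a}\to\nu$ and $\mu_b,\mu_{\tilde b}\to\nu'$. Weak convergence implies almost everywhere convergence of quantile functions. So $|a_i-\tilde a_i|\le\eta/2$ for all but $o(N)$ indices, and likewise for $b$. The difference of the two matrices is the sum of a matrix of operator norm at most $\eta/2$ and a matrix of rank $o(N)$. We conclude by \eqref{lip}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gluing}]
We first check exponential tightness. The measures $\mu_A$ and $\mu_B$ are exponentially tight by (A). By the Hoffman--Wielandt inequality, $\mu_X$ can be coupled with $\mu_A+\mu_B$ at quadratic cost at most $2c^2\|G\|_{HS}^2/N$. By \eqref{tail}, the triple is exponentially tight.

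Fix $\nu,\nu'$ of masses $\alpha,\alpha'$, and deterministic vectors with $\mu_{a^N}\to\nu$ and $\mu_{b^N}\to\nu'$. For a measure $\mu$ put
\begin{align*}
p_N(\eta)&=\Pp\big(\mu_{X(a^N,b^N)}\in B(\mu,\eta)\big),\\
\pi_N(r)&=\Pp\big(\mu_A\in B(\nu,r)\big)\,\Pp\big(\mu_B\in B(\nu',r)\big).
\end{align*}
By Lemma \ref{cont}, for $r$ small in terms of $\eta$ and for $N$ large,
\begin{equation}\label{sandwich}
\pi_N(r)p_N(\eta)\le\Pp\big(\mu_A\in B(\nu,r),\ \mu_B\in B(\nu',r),\ \mu_X\in B(\mu,2\eta)\big)\le\pi_N(r)p_N(3\eta).
\end{equation}

\emph{Regular deterministic blocks.} Suppose that $\nu$ and $\nu'$ are regular. Apply \eqref{sandwich} when $A/c$ and $B/c$ are GUE matrices, so that $X/c$ is one too. The rate of the middle term is given by Proposition \ref{triple}. The rate of $\pi_N$ is $I_{\alpha,c}(\nu)+I_{\alpha',c}(\nu')$, which is finite. Hence the lower and upper limits of $N^{-2}\log p_N(\eta)$ both tend to $-K_c(\mu\,|\,\nu,\nu')$ as $\eta\to0$. By (A), $\mu_{X(a^N,b^N)}$ satisfies a large deviation principle with good rate function $K_c(\cdot\,|\,\nu,\nu')$.

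\emph{General deterministic blocks.} Choose regular measures $\nu_k\to\nu$ and $\nu_k'\to\nu'$ of masses $\alpha,\alpha'$. Build the corresponding matrices with the same $G$. By Lemma \ref{cont} they approximate $X(a^N,b^N)$ in the sense of (B). So the same principle holds, with the rate function \eqref{Kext}. This rate function is independent of the choices made, by uniqueness of rate functions and Lemma \ref{cont}.

\emph{Random blocks.} We now know the rate of $p_N$ for all $\nu,\nu'$. Apply \eqref{sandwich} to the matrices $A,B$ of the theorem. The middle term has rate $I(\nu)+I'(\nu')+K_c(\mu\,|\,\nu,\nu')$. Points where $\nu$ or $\nu'$ has the wrong mass have infinite rate. We conclude by (A).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for positive piecewise constant profiles]
For $v\in\cT$, let $X_v$ be the principal submatrix of $X_N$ indexed by $\bigcup_{k\in v}I_k^{(N)}$. At a leaf, $\mu_{X_v}$ has the rate function $I_v=I_{\alpha_v,\sigma_v}$ of \eqref{leaf}.

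At an inner vertex, up to a permutation of the indices, $X_v$ is obtained by gluing the independent matrices $X_{v'}$ and $X_{v''}$ with $c=\sigma_v$. By induction, Theorem \ref{gluing} and contraction, $\mu_{X_v}$ satisfies a large deviation principle with good rate function
\[I_v(\mu)=\inf_{\nu,\nu'}\big\{I_{v'}(\nu)+I_{v''}(\nu')+K_{\sigma_v}(\mu\,|\,\nu,\nu')\big\}.\]
By the same induction, $I_v$ is infinite outside the regular measures, so only the expression \eqref{K} is used. We add \eqref{leaf} over the leaves and \eqref{K} over the inner vertices. The energies of the inner vertices other than the root cancel, and we obtain \eqref{formula}.
\end{proof}

\section{Continuous and non-negative profiles}\label{approx}

Let $\sigma$ be any hierarchical profile and let $\sigma^k$ be as in \eqref{gamma}. In the piecewise constant case we take $\sigma^k=\sigma+1/k$ and $\Sigma_N^k=\Sigma_N+1/k$. In the continuous case we take $\Sigma_N^k(i,j)=\sigma^k(i/N,j/N)$. Put $X_N^k=\Sigma_N^k\odot W_N$. By \eqref{lip},
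\[d(\mu_{X_N},\mu_{X_N^k})\le\big(\|\sigma-\sigma^k\|_\infty+o(1)\big)\frac{\|W_N\|_{HS}}{\sqrt N}.\]
In view of \eqref{tail}, fact (B) applies. It gives the large deviation principle with the rate function \eqref{gamma}, which depends only on $\sigma$.

It remains to identify the zeros of $I_\sigma$. The case $\sigma=0$ is trivial. Let $\varphi$ be a test function in the definition of $d$. As a function of the underlying standard Gaussian vector, $\int\varphi\,d\mu_{X_N}$ is Lipschitz with constant $\max_{i,j}|\Sigma_N(i,j)|/N$. Its mean converges to $\int\varphi\,d\mu_\sigma$ \cite{Gi,Hu}. Gaussian concentration and the large deviation lower bound give
\[I_\sigma(\mu)\ge\frac{d(\mu,\mu_\sigma)^2}{2\|\sigma\|_\infty^2}.\]
A good rate function attains its infimum $0$, so $I_\sigma$ vanishes exactly at $\mu_\sigma$. This completes the proof of Theorem \ref{main}. \qed

\section{The left tail of the largest eigenvalue}\label{left}

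We prove Theorem \ref{lefttail}. The probability measures carried by $]-\infty,x]$ form a closed set, so the upper bound follows from Theorem \ref{main}. The infimum of $I_\sigma$ on this set is attained. It is therefore zero exactly when $x\ge r_\sigma$.

The density of $X_N$ is proportional to $e^{-Q}$, where
\[Q(X)=\frac N2\sum_{i,j}\Sigma_N(i,j)^{-2}|X_{ij}|^2.\]
It is at least $e^{-CN^2}$ times the density of $(\min\sigma)W_N$. Hence $I_\sigma$ is finite on regular probability measures, and the infimum is finite.

For the lower bound, fix $\mu$ carried by $]-\infty,x]$ with $I_\sigma(\mu)<\infty$. By \eqref{formula}, $\mu$ is regular, so it has no atoms. For large $t$ let
\[F=\R\,\setminus\,]-t,x[,\qquad\epsilon=\mu(F)+t^{-3},\qquad k=\lfloor\epsilon N\rfloor.\]
Since $m_2(\mu)<\infty$, we have $t^2\epsilon\to0$ as $t\to\infty$. The set $\{\nu:\nu(F)<\epsilon\}$ is an open neighbourhood of $\mu$. By Theorem \ref{main} and \eqref{tail}, there is $M$ independent of $t$ such that the event
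\[E=\{\Tr X_N^2\le MN,\text{ and at most $k$ eigenvalues lie in }F\}\]
has probability at least $e^{-N^2(I_\sigma(\mu)+o(1))}$.

Write $X_N=U\diag(\lambda)U^*$. By Weyl's formula, the unordered eigenvalues and $U$ have density proportional to $\Delta(\lambda)^2e^{-Q(X_N)}$ with respect to Lebesgue and Haar measure. Up to a factor $2^N$, we may assume on $E$ that $\lambda=(\lambda',y)$ with $\lambda'\in\,]-t,x[^{N-k}$ and $y\in\R^k$. We replace $y$ by an arbitrary $y'\in[x-1,x]^k$, which forces $\lambda_{\max}\le x$. Let us estimate the cost.

Put $X'=U\diag(\lambda',0)U^*$ and $Y=U\diag(0,y)U^*$. The matrix with entries $\Sigma_N(i,j)^{-2}X'_{ij}$ is a combination of $p^2$ blocks of $X'$, so its operator norm is at most $Ct$. Hence
\[|Q(X'+Y)-Q(X')-Q(Y)|\le CNt\sum_i|y_i|\le Ct\sqrt{\epsilon M}\,N^2.\]
The same bound holds with $y'$ in place of $y$, and in that case $Q(Y)\le C\epsilon N^2$. So the replacement increases $Q$ by at most $C(t\sqrt{\epsilon M}+\epsilon)N^2$.

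The ratio $\Delta(\lambda',y)^2/\Delta(\lambda')^2$ is a product of at most $\epsilon N^2$ factors whose sum is at most $MN^2$. By the inequality of arithmetic and geometric means, it is at most $\exp(\epsilon N^2\log(M/\epsilon))$. The range of $y$ has volume $e^{o(N^2)}$. On the other hand $\int_{x-1}^x\log|y-u|\,dy\ge-2$ for every $u$, so Jensen's inequality gives
\[\int_{[x-1,x]^k}\frac{\Delta(\lambda',y')^2}{\Delta(\lambda')^2}\,dy'\ge e^{-4\epsilon N^2}.\]
Altogether,
\[\liminf_N\frac{\log\Pp(\lambda_{\max}(X_N)\le x)}{N^2}\ge-I_\sigma(\mu)-C(t\sqrt{\epsilon M}+\epsilon)-\epsilon\log\frac M\epsilon-4\epsilon.\]
We let $t\to\infty$ and optimize over $\mu$. \qed

\section{Log-concavity of the law of the eigenvalues}\label{logc}

We prove Theorem \ref{logconcave}. The idea of deducing log-concavity from a polytope model is taken from Okounkov \cite{Ok}. Empty blocks can be discarded. Log-concavity is preserved by weak limits, so after adding a small constant we may assume that $\sigma$ is positive.

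Divide \eqref{dens} by the density of the spectra of two independent GUE blocks, and rescale by $c$. This shows that for almost every $(a,b)$, the vector $\lambda(X(a,b))$ has the law of $\gamma$ when $H$ has density
\[\text{const}\cdot\frac{\Delta(\gamma)}{\Delta(a)\Delta(b)}\exp\Big(-\frac N{2c^2}\big(|\gamma|^2-|a|^2-|b|^2\big)\Big)\]
on the elements of $\cH_{m,n}$ with boundary data $a,b$. The constant does not depend on $(a,b)$.

We can thus generate the spectra $\lambda_v=\lambda(X_v)$ by sampling those of the leaves and then, going up the tree, one hive at each inner vertex. These variables range over a convex cone, and each $\lambda_v$ is a linear function of them. The Vandermonde factors of the inner vertices other than the root cancel. The joint density is therefore proportional to
\[\Delta(\lambda_{\rm root})\prod_{k=1}^p\Delta(\lambda_{\{k\}})\,\exp\Big(-\frac N2\sum_{v\in\cT}\big(\sigma_v^{-2}-\sigma_{v^\uparrow}^{-2}\big)|\lambda_v|^2\Big).\]
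Each $\Delta$ is a product of non-negative linear forms, and the coefficients in the exponential are non-negative by assumption. So this density is log-concave. By Pr\'ekopa's theorem \cite{Pr}, its linear image $\lambda_{\rm root}=\lambda(X_N)$ has a log-concave law.

Now let $\mu_0,\mu_1$ be probability measures and $0<t<1$. Let $\mu_t$ be the measure whose quantile function is the corresponding convex combination of theirs. Let $E_i(r)$ be the set of non-increasing $x\in\R^N$ with $\mu_x\in B(\mu_i,r)$, for $i\in\{0,t,1\}$. By convergence of quantile functions, for every $\eta>0$ there is $r>0$ such that, for large $N$,
\[(1-t)E_0(r)+tE_1(r)\subset E_t(\eta).\]
Log-concavity gives
\[\Pp(\lambda(X_N)\in E_t(\eta))\ge\Pp(\lambda(X_N)\in E_0(r))^{1-t}\,\Pp(\lambda(X_N)\in E_1(r))^t.\]
Theorem \ref{main} then yields $I_\sigma(\mu_t)\le(1-t)I_\sigma(\mu_0)+tI_\sigma(\mu_1)$. \qed

\begin{rem}
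The hypothesis of Theorem \ref{logconcave} implies the concavity assumption of \cite[Section 2]{Hu}. Indeed, if $\sum_k\psi_k=1$, then
\[\sum_{k,l}\sigma_{kl}^2\psi_k\psi_l=\sigma_{\rm root}^2-\sum_{v\ne{\rm root}}(\sigma_{v^\uparrow}^2-\sigma_v^2)\Big(\sum_{k\in v}\psi_k\Big)^2.\]
\end{rem}

\appendix
\section{Appendix: Proof of Proposition \ref{density}}\label{app}

Put $M=m+n$. We work with $h=H/N$, whose boundary increments are $a,b,\gamma$ themselves.

\emph{Integer points.} Let $a,b,\gamma$ be partitions with at most $m,n,M$ parts. The Littlewood--Richardson rule \cite[Section I.9]{Mac} says that $c^\gamma_{ab}$ counts the chains $a=\lambda^0\subset\dots\subset\lambda^n=\gamma$ with the following two properties.
\begin{itemize}
\item $\lambda^j/\lambda^{j-1}$ is a horizontal strip of size $b_j$, that is, $\lambda^j_r\ge\lambda^{j-1}_r\ge\lambda^j_{r+1}$ for all $r$.
\item For all $j$ and $r\ge0$, strip $j+1$ has no more boxes in the first $r+1$ rows than strip $j$ has in the first $r$ rows.
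\end{itemize}
These conditions force $\lambda^j_r=\gamma_r$ for $r\le j$ and $\lambda_r^j=0$ for $r>m+j$. So the chain is determined by
\[h(i,j)=\lambda^j_1+\dots+\lambda^j_{i+j},\qquad0\le i\le m,\quad0\le j\le n,\]
and the boundary increments of $h$ are $a,b,\gamma$. We have
\[D_1h(i,j)=\lambda^j_{i+j+1}-\lambda^{j+1}_{i+j+2},\qquad D_2h(i,j)=\lambda^{j+1}_{i+j+2}-\lambda^j_{i+j+2}.\]
Moreover $\ell(i,j)=h(i,j+1)-h(i+1,j)$ is the number of boxes of strip $j+1$ in the first $i+j+1$ rows. Thus $D_1h,D_2h\ge0$ are interlacing conditions, $D_3h\ge0$ is the second property, and $\ell(0,n-1)\ge0$. So $h\in\cH_{m,n}$.

Conversely, let $h\in\cH_{m,n}$ be an integer point whose $\gamma$ is a partition, and define $\lambda^j$ by the formulas above. Only three conditions are not among the defining inequalities of the cone or the monotonicity of $\gamma$. The first is $\lambda^{j+1}_{j+1}-\lambda^j_{j+1}=\ell(0,j)\ge0$, which was proved in Section \ref{scheme}. The second is $\lambda^j_{m+j}\ge0$, which holds because $D_1h\ge0$ gives $\lambda^j_{m+j}\ge\gamma_M$. The third is $b_{j+1}\le b_j$, which follows from concavity along columns. Hence $c^\gamma_{ab}$ is the number of integer points of $\cH_{m,n}$ with boundary increments $a,b,\gamma$.

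\emph{Semiclassical limit.} We follow Heckman's method \cite{He}. For vectors $x,t$ of the same length, let
\[\cI_x(t)=\int\exp\Tr\big(\diag(t)U\diag(x)U^*\big)\,dU,\]
where $U$ is Haar distributed on the unitary group. Let $s_\lambda$ be the Schur polynomial in $M$ variables, and put $\tilde\lambda_i=\lambda_i+M-i$. Weyl's formulas and the Harish-Chandra--Itzykson--Zuber formula give
\[s_\lambda(1,\dots,1)=\frac{\Delta(\tilde\lambda)}{\Pi_M},\qquad\frac{s_\lambda(e^{t/k})}{s_\lambda(1,\dots,1)}=\cI_{\tilde\lambda/k}(t)\,\frac{\Delta(t/k)}{\Delta(e^{t/k})}.\]
As $k\to\infty$, the last expression is $\cI_{\lambda/k}(t)+o(1)$, uniformly for $\lambda/k$ bounded. The same holds in $m$ or $n$ variables.

Fix a real vector $\gamma$ with positive and strictly decreasing entries, and let $\gamma^k=\lfloor k\gamma\rfloor$. Evaluate the branching rule
\[s_{\gamma^k}(x,y)=\sum_{a,b}c^{\gamma^k}_{ab}s_a(x)s_b(y)\]
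at $x=e^{t/k}$ and $y=e^{t'/k}$, and divide by $s_{\gamma^k}(1,\dots,1)$. The right side becomes a Riemann sum of mesh $1/k$ in the $mn$ free coordinates $h(i,j)$, $i\ge1$, $j\le n-1$. The domain of summation is bounded, by interlacing. Its indicator function converges almost everywhere, because each defining inequality involves a free coordinate. In the limit,
\[\cI_\gamma(t,t')=\int\cI_a(t)\,\cI_b(t')\,\frac{\Pi_M}{\Pi_m\Pi_n}\,\frac{\Delta(a)\Delta(b)}{\Delta(\gamma)}\,dh,\]
where the integral is over the elements of $\cH_{m,n}$ with the given $\gamma$.

The pair of diagonal blocks of $U\diag(\gamma)U^*$ has a compactly supported law, invariant under conjugation by $U(m)\times U(n)$. Such a law is determined by its Laplace transform at diagonal matrices, which here is $\cI_\gamma(t,t')$. The last display therefore identifies the law of the spectra of the two blocks given $\gamma$. The positivity of $\gamma$ is removed by adding a multiple of the identity to the matrix, and the same multiple of $i+j$ to $h$.

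Finally, the ordered eigenvalues of a GUE matrix of size $M$ have density
\[\frac{N^{M^2/2}}{(2\pi)^{M/2}\,\Pi_M}\,\Delta(\gamma)^2e^{-N|\gamma|^2/2}.\]
The values of $h$ on the left and top sides are the partial sums of $\gamma$, which is a change of variables of determinant $1$. We multiply the two densities and substitute $H=Nh$ in the $mn+M$ coordinates. This gives \eqref{dens}. \qed

\end{document}
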